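\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\db}{\bar\partial}
\newcommand{\epsi}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}

\numberwithin{equation}{section}

\begin{document}
\title[The inequality $K^2\ge 8\chi$]{The inequality\\
$K^2\ge 8\chi$\\for aspherical surfaces without property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an aspherical compact K\"ahler surface $S$ whose fundamental
group does not have Kazhdan's property (T) has non-negative signature, that
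is: $$K^2_S\ge 8\chi(S).$$
\end{abstract}

\maketitle
\section{introduction}

The purpose of this paper is to establish the following inequality:
\smallskip

\noindent{\em If $S$ is an aspherical compact K\"ahler surface and $\pi_1(S)$
does not have Kazhdan's property {\rm (T)}, then $K^2_S\ge 8\chi(S)$}.
\medskip

Equality holds for products of curves of positive genus. Property (T) fails
if a finite \'etale cover of $S$ is irregular. It also fails if $\pi_1(S)$
has an infinite amenable quotient, or acts isometrically with unbounded
orbits on a tree or on a real or complex hyperbolic space (\cite{bhv}). We
assume nothing about the finite covers of $S$, and no curvature condition.

The problem of how the fundamental group constrains the invariants of a
surface goes back to the Severi inequality $K^2_S\ge 4\chi(S)$ for minimal
surfaces of maximal Albanese dimension, proved by Manetti (\cite{manetti})
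for $K_S$ ample and by Pardini (\cite{pardini}) in general. Du and Ling
(\cite{dl}) recently obtained $K^2_S\ge 6\chi(S)$ when the Albanese map is
birational onto its image. For aspherical surfaces the invariants are
determined by the fundamental group, but their range is not understood (cf.
\cite{dp}). The signature $K^2_S-8\chi(S)$ is non-negative if $S$ has a
K\"ahler metric of non-positive curvature (\cite{zheng}). Albanese, Di Cerbo
and Lombardi (\cite{adl}) raise the question whether an aspherical surface of
general type can have negative signature; the general lower bound they give
amounts to $K^2_S\ge 3\chi(S)$. We answer this question except for groups
with property (T). That case is not settled here.
\medskip

In \cite{pardini} the multiplication maps of the Albanese variety are used
to construct curves that are negligible with respect to the surface. We
borrow this idea, but we work on the universal cover, where the negligible
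curves are the zero sets of Gaussian holomorphic sections. The number
$\chi(S)-K^2_S/8$ is the $L^2$ Euler characteristic of a square root $\theta$
of the canonical bundle. Following Gromov (\cite{gromov}), we twist $\theta$
by a connection of small curvature. Our connection is not integrable, and we
have no control on its growth. Asphericity allows us to choose it so that the
$(0,2)$ part of its curvature has a primitive with a simple pole along a
negligible curve, and so that the residue has non-degenerate Petri pairing.
From these data we construct a sequence of complexes whose even cohomology is
bounded, while the Euler characteristic of the $n$-th one is at least
$n(\chi(S)-K^2_S/8)$ (cf. Prop. \ref{trick}). The inequality follows by
letting $n\to\infty$.
\medskip

\noindent{\bf Notation and conventions.}
We write $\chi(S):=\chi(\mathcal O_S)$ and $\Gamma:=\pi_1(S)$. We denote by
$X$ the universal cover of $S$, with the pull-back of a K\"ahler metric, and
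by $F\subset X$ a relatively compact Borel fundamental domain. For $p\in X$
we fix holomorphic coordinates $z=(z_1,z_2)$ centred at $p$ and defined for
$|z|<3$, depending on $p$ in a Borel and $\Gamma$-equivariant way, by
translating finitely many charts of $S$. Line bundles are written additively.
Expectation is denoted by $\EE$, and statements on random objects hold almost
surely. The letter $c$ stands for a positive constant that may change from
line to line.

\section{The signature inequality}

We are going to prove the following slightly more general statement:
\begin{thm}\label{main}
Let $S$ be a compact K\"ahler surface such that $\pi_2(S)\otimes\Q=0$ and
$\pi_1(S)$ does not have property {\rm (T)}. Then:
$$K^2_S\ge 8\chi(S).$$
\end{thm}

If $S$ is also of general type, this means $c_1^2\ge 2c_2>c_2$. In
particular $S$ contains no Zariski dense entire curve, by \cite{mcq}.
\medskip

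From now on $S$ is as in Theorem \ref{main}, so that
$H^1(X,\R)=H^2(X,\R)=0$. We set $\delta:=\chi(S)-K^2_S/8$. The assumption on
$\Gamma$ is used only through the next result.

\begin{thm}[Mok, Korevaar--Schoen]\label{mok}
There are a separable complex Hilbert space, an action of $\Gamma$ on it by
complex affine isometries, and a non-constant equivariant holomorphic map $g$
from $X$ to this space.
\end{thm}
\begin{proof}
By \cite{mok}, \cite{ks} there is a non-constant harmonic map $f$ from $X$ to
a real Hilbert space, equivariant for an isometric action. Then $df$ is a
harmonic form on $S$ with values in a flat orthogonal bundle. By the K\"ahler
identities $\partial f$ is closed, and we take for $g$ a primitive of it.
\end{proof}

Next we recall von Neumann dimensions, in a random setting. Fix a finitely
generated free group mapping onto $\Gamma$ and a measure preserving action of
it on a standard probability space $\Omega$. An {\em equivariant bundle} is a
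Hermitian vector bundle $E$ on $X$ with isometric lifts $\ga_\omega$ of the
free generators $\ga$, measurable in $\omega\in\Omega$. A random tensor,
operator or closed subspace of $L^2(X,E)$ is {\em invariant} if $\ga_\omega$
carries its value at $\omega$ to its value at $\ga\omega$. For a positive
invariant operator $T$ we set
$$\tau(T):=\EE\tr(1_FT1_F).$$
For every bounded invariant $T$, the Hilbert--Schmidt norms of
$1_{\ga F}T1_F$ and $1_FT1_{\ga^{-1}F}$ have the same law. Summing over
$\ga\in\Gamma$ we get $\tau(T^*T)=\tau(TT^*)$, so $\tau$ is a faithful normal
trace. The {\em dimension} of an invariant subspace $U$ is the trace of the
projection onto it:
$$\dim U=\EE\int_F\rho_U,\qquad \rho_U:=\sum_l|b_l|^2,$$
where $(b_l)$ is an orthonormal basis of $U$. By polar decomposition,
dimension is preserved by injective invariant operators with dense range.

Let $L$ be a Hermitian holomorphic line bundle on $X$ with $\Gamma$-invariant
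curvature, and denote again by $L$ the class of its Chern form in
$H^2(S,\R)$. Since $X$ is simply connected, every element of $\Gamma$ lifts
to a holomorphic isometry of $L$, so $L$ is equivariant. Let $h^q(L)$ be the
dimension of the space of $L^2$ harmonic $(0,q)$-forms with values in $L$.

\begin{thm}[Atiyah, Gromov]\label{index}
One has: $$h^0(L)-h^1(L)+h^2(L)=\chi(S)+\tfrac12L(L-K_S).$$
\end{thm}
\begin{proof} This is the $L^2$ index theorem \cite{atiyah} for projective
actions. See \cite[\S 2.3]{gromov} and \cite{mm}.
\end{proof}

The curvature of $K_X$ is exact. Halving a primitive of it we obtain a
Hermitian holomorphic line bundle $\theta$ with invariant curvature and with
$2\theta\cong K_X$.

\section{Curves of small degree}

Fix an integer $n\ge2$ and put $g_n:=g/n$. Let $H$ be the trivial holomorphic
line bundle on $X$ with the metric $|1|^2=\exp(-|g_n|^2)$. Its curvature is
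$n^{-2}$ times a fixed non-zero semipositive invariant form. We set
$$L_m:=\theta+mH,\qquad m\in\mathbb Z.$$
For $p\in X$ the section
$e_p:=\exp(\langle g_n,g_n(p)\rangle-|g_n(p)|^2/2)$ of $H$ satisfies
$|e_p|^2=\exp(-|g_n-g_n(p)|^2)$, so it is bounded and has no zeros. Using
orthonormal coordinates and multi-indices $\alpha$, define
$$t:=n\sum_\alpha\zeta_\alpha\, g_n^\alpha/\sqrt{\alpha!},$$
where the $\zeta_\alpha$ are independent standard complex Gaussians. Up to
the factor $n$, this is the pull-back of the usual Gaussian entire function
(cf. \cite{hkpv}). It is a holomorphic section of $H$ with $\EE|t|^2=n^2$
everywhere. The covariance of $t$ is determined by its restriction to the
diagonal, hence the law of $t$ is preserved by all the lifts of $\Gamma$ to
$H$. Varying $\zeta_0$ and applying Sard's theorem, we see that $t$ vanishes
transversely along a smooth curve $C$.

Let $E_m$ be the graded bundle of $(0,\bullet)$-forms with values in $L_m$.
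In place of the Dolbeault complex of $L_m|_C$ we use the cone
$$Q_m^q:=E_m^q\oplus E_{m-1}^{q+1},\qquad d_0(s,v):=(\db s+tv,-\db v).$$
We denote by $\HH^q(Q_m)$ its space of $L^2$ harmonic elements of degree $q$.

\begin{prop}\label{small}
There are positive integers $c_1,c_2$, independent of $n$, such that:
\begin{enumerate}
\item[(i)] $h^0(L_{-m})=h^2(L_m)=0$ for $m\ge c_1n^2$;
\item[(ii)] $\dim\HH^q(Q_m)\le c_2/n^2$ for $|m|\le(c_1+2)n^2$ and all $q$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) If $c_1$ is large, then $L_{-m}$ has negative degree with respect to the
K\"ahler class. After multiplying its metric by a function on $S$, the trace
of its curvature is a negative constant. Then $h^0(L_{-m})=0$ by the Bochner
formula, and $h^2(L_m)=0$ by Serre duality.

(ii) In this proof the constants do not depend on $n$. The Laplacian of $Q_m$
is $\Delta_{\db}+|t|^2+R$, with $R$ of order zero and $|R|\le c|\nabla t|$.
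The curvatures of $L_m$ and $L_{m-1}$ are uniformly bounded. By the
Weitzenb\"ock formula, every harmonic $x$ satisfies
\begin{equation}\label{bochner}
\Delta_X|x|^2\le(W-4|t|^2)|x|^2,\qquad W:=c(1+|\nabla t|),
\end{equation}
where $\Delta_X\ge0$ is the Laplacian on functions. The same inequality holds
for $\rho:=\rho_{\HH^q(Q_m)}$.

Fix $p\in X$ and write $t/e_p=n\zeta+\psi$ with $\psi(p)=0$. Then $\zeta$ is
a standard Gaussian, and $\psi$ is an independent Gaussian holomorphic
function of variance $n^2(\exp|g_n-g_n(p)|^2-1)$, which is at most $c$ on the
chart at $p$. So all the moments of $A:=1+\sup_{|z|\le2}|\psi|$ are uniformly
bounded. On $|z|\le1$ we have $W\le c(A+|\zeta|)$. The mean value inequality,
applied to (\ref{bochner}), gives
\begin{equation}\label{density}
\rho(p)\le c(A+|\zeta|)^2.
\end{equation}
The function $\EE\rho$ descends to $S$, hence
$\EE\int_F(W-4|t|^2)\rho\ge0$. It follows that
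$$\dim\HH^q(Q_m)\le\EE\int_F\max(1+W-4|t|^2,0)\,\rho.$$
Since $|t(p)|=n|\zeta|$, the integrand vanishes at $p$ unless
$|\zeta|^2\le cA/n^2$. In that case it is at most $cA^3$. As $\zeta$ and $A$
are independent, its expectation is at most $c\,\EE A^4/n^2$.
\end{proof}

For the rest of the construction $n$ is fixed, constants may depend on it,
and we only use indices $m$ in the range of Proposition \ref{small}, (ii).

For every $\ga\in\Gamma$ such that $C\cap\ga F$ has positive area and for
every $i\ge1$, choose a point $p_{\ga,i}\in C\cap\ga F$, independently and
uniformly with respect to area. These points form a dense subset $Z$ of $C$.
Choose also independent variables $\xi_p$, $p\in Z$, uniform in $[-1,1]$. Our
probability space $\Omega$ is the space of the data $(t,Z,\xi)$.

In the chart at $p\in Z$ write $t=z_1h_1+z_2h_2$, with
$h_j:=e_p\int_0^1\partial_j(t/e_p)(rz)\,dr$. Set
$$\kappa:=\frac{\bar z_1d\bar z_2-\bar z_2d\bar z_1}{|z|^4},\qquad
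\varphi:=\frac{\bar z_2h_1-\bar z_1h_2}{|z|^2},$$
so that $\db\kappa=0$ and $\db\varphi=t\kappa$ away from $p$. Let $\eta$ be a
fixed smooth function of $z$, equal to $0$ near $p$ and to $1$ for
$|z|\ge1/2$. The compactly supported forms
$$B_p:=\db\eta\wedge\kappa,\qquad u_p:=-\varphi\,\db\eta$$
satisfy $\db u_p=tB_p$. By the Bochner--Martinelli formula, there is a
constant $c_0\ne0$ such that for $f$ holomorphic:
\begin{equation}\label{bm}
\int B_p\wedge f\,dz_1\wedge dz_2=c_0f(p).
\end{equation}
For $p=p_{\ga,i}$ put $r_p:=2^{-i}(1+\sup_{|z|\le1}|t|)^{-1}$, and define
$$B:=\sum_{p\in Z}\xi_pr_pB_p,\qquad u:=\sum_{p\in Z}\xi_pr_pu_p.$$
Thus $B$ is a $(0,2)$-form and $u$ is a $(0,1)$-form with values in $H$. They
are invariant, they and their derivatives are uniformly bounded, and
\begin{equation}\label{uB}
\db u=tB.
\end{equation}
We omit the sign $\wedge$ when forms act by multiplication. By (\ref{uB}),
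the bounded operator
$$w\colon Q^q_m\to Q^{q+1}_{m+1},\qquad w(s,v):=(-us,Bs+uv)$$
anticommutes with $d_0$. Followed by harmonic projection, it gives a map
$\bar w\colon\HH^0(Q_m)\to\HH^1(Q_{m+1})$.

\begin{prop}\label{petri}
The map $\bar w$ is injective for $m\le0$ and has dense range for $m\ge0$.
\end{prop}
\begin{proof}
{\em Step 1.} The complexes $Q_{m+1}$ and $Q_{-m}$ are dual, the pairing
between $Q^1_{m+1}$ and $Q^0_{-m}$ being
$$\langle(\alpha,\mu),(s',v')\rangle:=\int_X(\mu s'-\alpha\wedge v').$$
Since $X$ is complete, this identifies $\HH^0(Q_{-m})$ with the dual of
$\HH^1(Q_{m+1})$. For $L^2$ cocycles $x=(s,v)$ of $Q^0_m$ and $x'=(s',v')$ of
$Q^0_{-m}$ set
$$P(x,x'):=\langle wx,x'\rangle=\int_X\bigl(Bss'+u\wedge(vs'+sv')\bigr).$$
This expression is symmetric and depends only on the harmonic projections of
$x$ and $x'$. So both statements reduce to the following: if $m\le0$,
$x\in\HH^0(Q_m)$ and $P(x,x')=0$ for all $x'$, then $x=0$.
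\smallskip

{\em Step 2.} We show that for such an $x=(s,v)$ one has $s|_C=0$. Let $P_p$
be defined as $P$, with $(B_p,u_p)$ in place of $(B,u)$, and let $x,x'$ be
smooth cocycles. Adding to $x$ a compactly supported coboundary
$(t\sigma,-\db\sigma)$ changes neither $P_p(x,x')$ nor $s(p)$, and likewise
for $x'$. In this way we can make $v=v'=0$ on $|z|\le1$. Then $s,s'$ are
holomorphic there, and (\ref{bm}) gives
\begin{equation}\label{point}
P_p(x,x')=c_0\,s(p)s'(p)/(dz_1\wedge dz_2).
\end{equation}
Let $e$ be the $(-2m)$-th power of one of the sections $e_{p'}$, $p'\in X$.
Then $(x,x')\mapsto P(x,ex')$ is a bounded symmetric bilinear form on
$\HH^0(Q_m)$, a space that does not depend on $\xi$.

Fix $t$, $Z$, a point $p\in Z$, and all the coefficients except $\xi_p$.
Suppose that for two values $\xi_p\ne\xi_p'$ the radical of this form
contains elements $x$, respectively $x'$, with $s(p)\ne0$ and $s'(p)\ne0$.
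Evaluating both forms on $(x,x')$ and subtracting we get
$(\xi_p-\xi'_p)r_pP_p(x,ex')=0$, contradicting (\ref{point}). So at most one
value of $\xi_p$ is exceptional. By Fubini's theorem, almost surely every
element of the radical has $s=0$ on $Z$, hence on $C$.
\smallskip

{\em Step 3.} It remains to show that the invariant subspace
$$N:=\{(s,v)\in\HH^0(Q_m):\ s|_C=0\}$$
is zero. Let $x=(s,v)\in N$. On the ball $|z|<1$ at a point $p\in X$ solve
$\db\sigma_1=-v$ with $\|\sigma_1\|\le c\|v\|$. Then $s-t\sigma_1$ is
holomorphic and vanishes on $C$, so it equals $th$ with $h$ holomorphic.
Therefore $\sigma:=s/t=\sigma_1+h$ is smooth on $X$ and
$x=(t\sigma,-\db\sigma)=d_0(0,\sigma)$.

By the mean value inequality for $|h|^{2/3}$ and H\"older's inequality, on
$|z|<1/2$ we have $|h|\le c\|th\|_{L^2}\|1/t\|_{L^1}$, the norms being taken
on $|z|<1$. Hence
$$\|\sigma\|_{L^2(|z|<1/2)}\le
c\,(1+\sup_{|z|<1}|t|)\Bigl(1+\int_{|z|<1}|t|^{-1}\Bigr)\|x\|_{L^2(|z|<1)}.$$
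Summing over a $\Gamma$-invariant locally finite cover by such balls, we find
an invariant random function $M$ with $\int|\sigma||x|\le\int M|x|^2$ for all
$x\in N$. Since $\EE|t|^{-3/2}<\infty$, (\ref{density}) and H\"older's
inequality give $\EE\int_FM\rho_N<\infty$.

Let $x_l$ be the projections to $N$ of an orthonormal basis of the $L^2$
sections over $F$. By the trace property,
$$\EE\sum_l\int_XM|x_l|^2=\EE\int_FM\rho_N<\infty.$$
So for $x=x_l$ the function $|\sigma||x|$ is integrable. Integrating by parts
with cut-off functions, we get $\|x\|^2=(d_0(0,\sigma),x)=0$. Thus all the
$x_l$ vanish and $\dim N=0$.
\end{proof}

\section{Twisting and lengths}

We call an invariant random function $M\ge0$ {\em tame} if, for every
$r\ge1$, the moment $\EE M(p)^r$ is bounded on $X$. For functions depending
on the parameter $\epsi$ below, the bounds are required to be uniform in
$\epsi$. A tensor is tame if the norms of all its covariant derivatives are
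tame. By the Sobolev inequality, their suprema on unit balls are then tame
too. A differential operator is tame if its coefficients are. For instance
$t$, $u$ and $B$ are tame.

The next lemma is the essential use of the assumption on $\pi_2(S)$.

\begin{lem}\label{twist}
There is a random purely imaginary smooth $1$-form $a$ on $X$ such that $da$
is invariant and tame, and $(da)^{0,2}=B$.
\end{lem}
\begin{proof}
The Hodge decomposition of a self-dual $L^2$ form $b$ reads $b=h+b'+*b'$,
with $h$ harmonic and $b'$ a limit of exact forms. The form
$\mathcal Rb:=h+2b'$ is closed and its self-dual part is $b$. Since
$d^*\mathcal Rb=2d^*b$, the $\Gamma$-equivariant operator $\mathcal R$ is
bounded on every Sobolev space. Put
$\beta_p:=r_p\mathcal R(B_p-\overline{B_p})$. Anti-self-dual forms have type
$(1,1)$, so $\beta_p^{0,2}=r_pB_p$.

For fixed $i$ the supports of the forms $B_{p_{\ga,i}}$ have bounded overlap.
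Hence $\|\sum\alpha_p\beta_p\|_{C^k}\le c(\sum\alpha_p^2)^{1/2}$ for every
finitely supported real sequence $(\alpha_p)$, with $c$ depending only on
$k$. By duality $\sum_p|\nabla^k\beta_p|^2\le c$ at every point. By
Khintchine's inequality the series $\beta:=\sum\xi_p\beta_p$ converges
unconditionally, with all derivatives and in all moments, to a tame invariant
closed form, and $\beta^{0,2}=B$.

Since $H^2(X,\R)=0$, the operator $d$ maps smooth $1$-forms onto closed
$2$-forms. A continuous linear surjection of Fr\'echet spaces has a
continuous section, so we can choose a primitive $a$ of $\beta$ measurably.
\end{proof}

For $0\le\epsi\le1$ we add $\epsi a$ to the connections of all the $L_m$.
Since $X$ is simply connected, we can multiply the lifts of the generators by
unitary functions, the same for all $m$, so that the new connections are
invariant. The operator $\db_\epsi:=\db+\epsi a^{0,1}$ on $E_m$ satisfies
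$\db_\epsi^2=\epsi B$.

Let $y$ be a variable with $y^n=0$, to be thought of as $\epsi/t$. We set
$$\bE_m:=\bigoplus_{i=0}^{n-1}E_{m+i}\,y^i,\qquad D:=\db_\epsi-yu.$$
Multiplication by $t$ maps $\bE_{m-1}$ to $\bE_m$, multiplication by $y$ maps
$\bE_m$ to $\bE_{m-1}$, and both commute with $D$. By (\ref{uB}):
\begin{equation}\label{D2}
D^2=(\epsi-ty)B.
\end{equation}
Finally, we set
$$\bQ^q_m:=\bE^q_m\oplus\bE^{q+1}_{m-1},\qquad
d(s,v):=(Ds+tv,\ yBs-Dv).$$
By (\ref{D2}) we have $d^2=\epsi B$. For $\epsi=0$ this is the complex
$\bigoplus_{i<n}Q_{m+i}\,y^i$ with differential $d_0+yw$.
\medskip

In the rest of this section $(E,d)$ is either $(E_m,\db_\epsi)$ or
$(\bQ_m,d)$; what we say for $\epsi=0$ applies also to $(Q_m,d_0)$. Put
$$\Delta:=dd^*+d^*d=(d+d^*)^2-\epsi(B+B^*).$$
Since $X$ is complete and $B$ is bounded, $d+d^*$ and $\Delta$ are
essentially self-adjoint (\cite{chernoff}), and the domain of $d+d^*$ is the
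intersection of the domains of $d$ and $d^*$. In a radial gauge at any point,
the lower order coefficients of $\Delta$ have tame local norms. The constants
in the interior elliptic estimates are polynomial in these norms. So for
every $k$ there are an integer $l$ and a tame function $M$ such that
\begin{equation}\label{elliptic}
|\nabla^kx|(p)\le M(p)\,\|(1+\Delta)^lx\|.
\end{equation}
Let $U^q_\epsi(\la)$ be the spectral subspace of $\Delta$ in degree $q$ for
the interval $[0,\la]$. By (\ref{elliptic}) its dimension is bounded
independently of $\epsi$. We set $h^q(E):=\dim U^q_0(0)$, so that
$h^q(E_m)=h^q(L_m)$.

\begin{lem}\label{semi}
For $\la>0$ one has:
$$h^q(E)\le\liminf_{\epsi\to0}\dim U^q_\epsi(\la)\le
\limsup_{\epsi\to0}\dim U^q_\epsi(\la)\le\dim U^q_0(\la).$$
\end{lem}
\begin{proof}
Fix $\omega$. As $\epsi\to0$ the coefficients of $d$ converge smoothly on
compact sets. An element $x\in U^q_0(0)$ is a limit of compactly supported
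sections whose energy at $\epsi=0$ tends to $0$. So the projection of $x$ to
$U^q_\epsi(\la)$ tends to $x$, and the first inequality follows from Fatou's
lemma.

By (\ref{elliptic}), unit vectors $x_\epsi\in U^q_\epsi(\la)$ have a
subsequence converging smoothly on compact sets. The limit $x$ satisfies
$\|\Delta^kx\|\le\la^k$ for all $k\ge0$, so it lies in the unit ball of
$U^q_0(\la)$. Hence $\limsup\rho_{U^q_\epsi(\la)}\le\rho_{U^q_0(\la)}$
pointwise. These densities are uniformly integrable by (\ref{elliptic}), and
the last inequality follows.
\end{proof}

We want to regard $(E,d)$ as a complex modulo $\epsi$ and to measure its
cohomology. For this we use an analogue of the normalized length of Faltings
(\cite{faltings}).

Let $\epsi$ run over $1/2,1/3,\dots$, and let $\lim$ denote the limit along a
fixed free ultrafilter. An {\em object} is a sequence $U=(U_\epsi)$ of
invariant subspaces, of bounded dimension, of the spaces of $L^2$ sections of
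equivariant bundles; we put $\dim U:=\lim\dim U_\epsi$. Closed densely
defined invariant operators on a space of finite dimension are
$\tau$-measurable. They can be added and composed, and they have generalized
singular values $\mu_r$, $r>0$ (see \cite{fk}). A sequence $T=(T_\epsi)$ of
such operators is {\em bounded in measure} if
$\sup_\epsi\mu_r(T_\epsi)<\infty$ for all $r>0$. Equivalently, for every
$r>0$ the $T_\epsi$ are uniformly bounded on invariant subspaces of
codimension at most $r$.

With these sequences as morphisms, the objects form an additive category in
which every morphism has a kernel, and this kernel is a direct summand. We
call {\em module} an additive contravariant functor from this category to
abelian groups, and we identify $U$ with the module $\mathrm{Hom}(-,U)$. A
module is {\em coherent} if it is the cokernel of a morphism $U\to U'$.
Kernels, cokernels and extensions of coherent modules are coherent
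(\cite{auslander}). Moreover the image of $T\colon U\to U'$ is isomorphic to
the object $(\ker T)^\perp$. We say that a module has {\em finite length} if
it is coherent and killed by a power of the scalar sequence $\epsi$.

\begin{lem}\label{length}
There is a function $\ell\ge0$ on modules of finite length that is additive
in short exact sequences and satisfies $\ell(U/\epsi U)=\dim U$.
\end{lem}
\begin{proof}
A coherent module killed by $\epsi^k$ is the cokernel of some
$T\colon U\to U'$ such that the $T_\epsi$ are injective with dense range and
$\epsi^kT^{-1}$ is bounded in measure. For such a $T$ define
$$\ell(T):=\int_0^{\dim U}\lim\frac{\log\mu_r(T_\epsi)}{\log\epsi}\,dr.$$
The integrand is monotone with values in $[0,k]$. Clearly
$\ell(\epsi\cdot\mathrm{id}_U)=\dim U$, and isomorphisms have $\ell=0$.

We claim that $\ell(TT')=\ell(T)+\ell(T')$. Suppose first that $T$, $T'$,
$\epsi^kT^{-1}$ and $\epsi^kT'^{-1}$ are uniformly bounded in norm. Then
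$\ell(T)=\lim\tau(\log|T_\epsi|)/\log\epsi$, and the claim is the
multiplicativity of the Fuglede--Kadison determinant (\cite{fuka}). In
general we reach this case by truncating the spectra of $|T|$ and $|T'|$,
which changes $T$, $T'$ and $TT'$ by operators of rank at most $r_0$, with
$r_0$ arbitrarily small. If $R$ has rank at most $r_0$, then
$\mu_{r+r_0}(T+R)\le\mu_r(T)$. So the three values of $\ell$ change by at
most $2kr_0$, and the claim follows.

If $T_1$ and $T_2$ present the same module, then $T_1\oplus\mathrm{id}$ and
$\mathrm{id}\oplus T_2$ differ by isomorphisms of source and target
(Schanuel's lemma). Hence $\ell(\coker T):=\ell(T)$ is well defined. Given
$0\to N'\to N\to N''\to0$, a presentation of $N$ factors as $T''T'$, where
$T''$ presents $N''$ and $T'$ presents $N'$. So $\ell$ is additive.
\end{proof}

Now we attach a module $E^\sharp$ to the bundle $E$. An element of
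$E^\sharp(U)$ is a sequence of operators
$x_\epsi\colon U_\epsi\to L^2(X,E)$, bounded in measure and invariant for the
$\epsi$-twisted lifts, with the following property. For all $k$ and $r>0$
there are invariant subspaces of $U_\epsi$ of codimension at most $r$, and a
tame function $M$, such that for $b$ in these subspaces $x_\epsi b$ is of
class $C^k$ and
\begin{equation}\label{sharp}
|\nabla^j(x_\epsi b)|\le M\|b\|,\qquad j\le k.
\end{equation}
A pointwise bound $|Tb|\le M\|b\|$ gives
$\tau(T^*T)=\tau(TT^*)\le c\,\EE\int_FM^2$, as one sees by truncating $M$. By
Chebyshev's inequality it therefore implies boundedness in measure. Hence
tame differential operators act on the modules $E^\sharp$. By this remark and
(\ref{elliptic}), $x$ lies in $E^\sharp(U)$ if and only if $\Delta^lx$ is
bounded in measure for every $l\ge0$. In particular:
\smallskip

\noindent$(*)$ {\em bounded Borel functions of $\Delta$ act on $E^\sharp$, and
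$U^q(\la):=(U^q_\epsi(\la))$ is a direct summand of $(E^q)^\sharp$.}
\smallskip

The quotient $E/\epsi:=E^\sharp/\epsi E^\sharp$ is a complex of modules. We
write $\equiv$ for congruence modulo $\epsi E^\sharp$.

\begin{prop}\label{upper}
If $H^q(E/\epsi)$ is coherent, then $\ell(H^q(E/\epsi))\le h^q(E)$.
\end{prop}
\begin{proof}
Fix $\la>0$. Let $P$ be the projection onto $U:=U^q(2\la)$ and put
$G:=\Delta^{-1}(1-P)$. We claim that an element $x$ of degree $q$ with
$dx\equiv0$ and $Px\equiv0$ is a coboundary modulo $\epsi$. Granting this,
$H^q(E/\epsi)$ is a quotient of a submodule of $U/\epsi U$, and this
submodule may be taken finitely generated, hence coherent. So
$\ell(H^q(E/\epsi))\le\dim U$, and we conclude by Lemma \ref{semi}, letting
$\la\to0$.

To prove the claim we may assume $Px=0$. Then $x=dd^*Gx+d^*dGx$, and it is
enough to show that $dGx\equiv0$. Let $P'$ be the projection onto
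$U^{q+1}(\la)$. From
\begin{equation}\label{comm}
\Delta d-d\Delta=\epsi(d^*B-Bd^*)
\end{equation}
we get $\Delta dGx\equiv dx\equiv0$, so $(1-P')dGx\equiv0$ by $(*)$. Again by
(\ref{comm}), the bounded operator $T:=P'd(1-P)$ satisfies
$$T=\Delta TG-\epsi P'(d^*B-Bd^*)G.$$
Here $\|\Delta TG\|\le\|T\|/2$, while $P'd^*$, $B$, $G$ and $d^*G$ are
uniformly bounded. Hence $\|T\|\le c\epsi$. Since $T$ takes values in
$U^{q+1}(\la)$, it follows from $(*)$ that $P'dGx=TGx\equiv0$.
\end{proof}

\begin{prop}\label{euler}
The modules $H^q(E_m/\epsi)$ have finite length, and:
$$\sum_q(-1)^q\ell(H^q(E_m/\epsi))\ge\delta.$$
\end{prop}
\begin{proof}
Fix $\la>0$. For $q=0,2$ let $P_q$ be the projection onto $U^q:=U^q(\la)$ and
put $G_q:=\Delta^{-1}(1-P_q)$. In degree $1$ the operators
$$\Pi_0:=dG_0d^*,\qquad\Pi_2:=d^*G_2d$$
are idempotent, and $\Pi_0\Pi_2\equiv\Pi_2\Pi_0\equiv0$ because
$d^2=\epsi B$. Put $\Pi:=1-\Pi_0-\Pi_2$. Then $(P_0,\Pi,P_2)$ is an
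idempotent endomorphism of the complex $E_m/\epsi$, and $(G_0d^*,d^*G_2)$ is
a homotopy between it and the identity. So $E_m/\epsi$ has the same
cohomology as
\begin{equation}\label{finite}
U^0/\epsi U^0\longrightarrow Y\longrightarrow U^2/\epsi U^2,
\end{equation}
where $Y$ is the image of $\Pi$.

Let $P$ be the projection onto $U:=U^1(4\la)$, and put $G:=\Delta^{-1}(1-P)$
and $A:=dP_0d^*+d^*P_2d$. If $x\equiv\Pi x$, then $d^*x\equiv P_0d^*x$ and
$dx\equiv P_2dx$. Therefore
\begin{equation}\label{retract}
x=Px+G\Delta x\equiv Px+GAx.
\end{equation}
This shows that $Y$ is a retract of the reduction modulo $\epsi$ of
$U\oplus U^0\oplus U^2$. So $Y$ is coherent, and the first statement follows.

Suppose moreover that $Px\equiv0$. By (\ref{retract}), $x=GAx+\epsi x'$ with
$x'$ in $E_m^\sharp$. Since $\|GA\|\le1/2$, we get
$$x=\epsi\bigl(x'+GA(1-GA)^{-1}x'\bigr).$$
By $(*)$, the operator $A$ sends every sequence that is bounded in measure
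into $E_m^\sharp$. Hence $x\equiv0$. Thus $Y$ embeds in $U/\epsi U$, and the
Euler characteristic of (\ref{finite}) is at least
$\dim U^0-\dim U+\dim U^2$. By Lemma \ref{semi}, letting $\la\to0$, it is at
least $\sum(-1)^qh^q(L_m)$. By Theorem \ref{index} this number equals
$\delta+m^2H^2/2$, and $H^2\ge0$.
\end{proof}

\section{Proof of the inequality}

By (\ref{D2}), the operator $D$ induces a differential on
$$\Lambda_m:=\bE_m^\sharp/(\epsi-ty)\bE_m^\sharp.$$
This is a complex in degrees $0,1,2$, killed by $\epsi^n$. Theorem \ref{main}
will be deduced from the following:

\begin{prop}\label{trick}
The cohomology modules of $\Lambda_m$ have finite length. Their lengths
$\ell^q_m:=\ell(H^q(\Lambda_m))$ satisfy:
\begin{enumerate}
\item[(i)] $\ell^0_0-\ell^1_0+\ell^2_0\ge n\delta$;
\item[(ii)] $\ell^0_0+\ell^2_0\le(2c_1+3)c_2$.
\end{enumerate}
\end{prop}
\begin{proof}
Filter $\bE^\sharp_m$ by the powers of $y$. On the graded pieces $\epsi-ty$
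acts as $\epsi$, which is injective. So $\epsi-ty$ is injective, and
$\Lambda_m$ has a filtration by subcomplexes with quotients $E_{m+i}/\epsi$,
$0\le i<n$. By Proposition \ref{euler} its cohomology has finite length and
(i) holds. Put $k:=c_1n^2+n$. The same filtration and Propositions
\ref{upper} and \ref{small}, (i), give:
\begin{equation}\label{ends}
\ell^0_{-k}=\ell^2_k=0.
\end{equation}

Next we show that the cone of $t\colon\Lambda_{m-1}\to\Lambda_m$ has the same
cohomology as $\bQ_m/\epsi$. Define operators on $\bQ_m^\sharp$ by
$$d'(s,v):=(Ds+tv,-Dv),\qquad h(s,v):=(0,ys).$$
They commute with $B$ and satisfy
$$d'^2=(\epsi-ty)B,\qquad d=d'+Bh,\qquad d'h+hd'=ty,\qquad h^2=0.$$
The cone in question is $\bQ_m^\sharp/(\epsi-ty)$ with the differential $d'$.
For $(\partial,f)$ equal to $(d,\epsi)$ or to $(d',\epsi-ty)$, consider the
complex
$$T(\partial,f)^q:=(\bQ_m^q)^\sharp\oplus(\bQ_m^{q+1})^\sharp,\qquad
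(x,x')\mapsto(\partial x+fx',\,-Bx-\partial x').$$
Since $f$ is injective, the first projection
$T(\partial,f)\to\bQ_m^\sharp/f$ has acyclic kernel. By the identities above,
$(x,x')\mapsto(x+hx',x')$ is an isomorphism of complexes
$T(d,\epsi)\to T(d',\epsi-ty)$. So we have a long exact sequence
$$\cdots\to H^q(\Lambda_{m-1})\to H^q(\Lambda_m)\to H^q(\bQ_m/\epsi)\to
H^{q+1}(\Lambda_{m-1})\to\cdots$$
In particular $H^q(\bQ_m/\epsi)$ is coherent. By Proposition \ref{upper} and
(\ref{ends}) we obtain:
\begin{equation}\label{sums}
\ell^0_0\le\sum_{m=-k+1}^0h^0(\bQ_m),\qquad
\ell^2_0\le\sum_{m=1}^kh^1(\bQ_m).
\end{equation}

The right hand sides refer to the untwisted complexes
$\bigoplus_{i<n}Q_{m+i}\,y^i$, with differential $d_0+yw$. To estimate them
we apply the construction $\sharp$ to constant sequences of untwisted
complexes. On the orthogonal complement of $\ker\Delta$ in $U_0^q(1)$ the
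operator $\Delta^{-1}$ is $\tau$-measurable. So, by $(*)$, the cohomology of
$Q_m^\sharp$ and of $\bQ_m^\sharp$ is now represented by the spaces of
harmonic elements. Since inverses are $\tau$-measurable, Proposition
\ref{petri} says that $w\colon H^0(Q_j^\sharp)\to H^1(Q_{j+1}^\sharp)$ is
injective for $j\le0$ and surjective for $j\ge0$. Put $\varrho:=c_2/n^2$. All
the indices that occur are in the range of Proposition \ref{small}, (ii), so
the filtration by powers of $y$ gives $h^0(\bQ_m)\le n\varrho$.

Let $m\le2-n$, and let $x=\sum_{j\ge i}x_jy^j$ be a cocycle of degree $0$
with $i\le n-2$. Then $d_0x_i=0$ and $wx_i=-d_0x_{i+1}$. By injectivity
$x_i=d_0\sigma$ for some $\sigma$, and subtracting the coboundary of
$\sigma y^i$ we increase $i$. So $H^0(Q^\sharp_{m+n-1})$ maps onto
$H^0(\bQ_m^\sharp)$, and $h^0(\bQ_m)\le\varrho$.

Let $m\ge0$, and let $x=\sum_{j\ge i}x_jy^j$ be a cocycle of degree $1$ with
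$i\ge1$. By surjectivity $x_i=w\sigma+d_0\sigma'$ with $d_0\sigma=0$, and
subtracting the coboundary of $\sigma y^{i-1}+\sigma'y^i$ we increase $i$. So
$H^1(\bQ_m^\sharp)$ embeds in $H^1(Q_m^\sharp)$, and
$h^1(\bQ_m)\le\varrho$.

Substituting in (\ref{sums}), we get
$$\ell^0_0+\ell^2_0\le(2k+n^2)\varrho\le(2c_1+3)c_2,$$
which is statement (ii).
\end{proof}

\begin{proof}[Proof of Thm. \ref{main}]
Since $\ell^1_0\ge0$, Proposition \ref{trick} gives:
$$\chi(S)-K^2_S/8\le(2c_1+3)c_2/n\qquad\forall n\ge2.$$
By Proposition \ref{small} the constants $c_1$ and $c_2$ do not depend on
$n$. Letting $n\to\infty$, we conclude that
$$K^2_S\ge 8\chi(S).$$
\end{proof}

\end{document}
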